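\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\def\ni{\noindent}
\def\cD{{\mathscr D}}\def\cO{{\mathscr O}}\def\cX{{\mathscr X}}
\def\bR{{\mathbb R}}\def\bC{{\mathbb C}}\def\bQ{{\mathbb Q}}\def\bZ{{\mathbb Z}}\def\bA{{\mathbb A}}
\def\fo{{\mathfrak o}}\def\fa{{\mathfrak a}}\def\fc{{\mathfrak c}}\def\fd{{\mathfrak d}}
\def\fe{{\mathfrak e}}\def\ff{{\mathfrak f}}\def\fm{{\mathfrak m}}
\def\Nrd{{\rm Nrd}}\def\Trd{{\rm Trd}}\def\vol{{\rm vol}}\def\Ht{{\rm ht}}
\def\SL{{\rm SL}}\def\PSL{{\rm PSL}}\def\PGL{{\rm PGL}}
\def\ep{\varepsilon}
\def\sect#1{\vskip6mm\begin{center}{\bf #1}\end{center}\vskip2mm}
\def\no#1{\vskip2mm\ni{\bf #1}}

\begin{document}
\title{The density conjecture for congruence lattices of type $A_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\sect{1. Introduction}

\no{1.1.} For an irreducible unitary representation $\pi$ of a semisimple Lie group $H$, let $p(\pi)$ be the infimum of the numbers $p\geqslant 2$ such that the matrix coefficients of a dense set of vectors of $\pi$ lie in $L^p(H)$. Thus $p(\pi)=2$ exactly when $\pi$ is tempered. For a lattice $\Gamma$ in $H$, let $V(\Gamma)$ be its covolume and $m(\pi,\Gamma)$ the multiplicity of $\pi$ in the discrete spectrum of $L^2(\Gamma\backslash H)$. Sarnak's density conjecture predicts that nontempered representations occur rarely for congruence lattices. It goes back to Sarnak and Xue [SX]. In the form stated by Golubev and Kamber ([GK], Conjecture 1.1), it asserts that for a compact subset $\Omega$ of the unitary dual of $H$, and $p>2$,
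\begin{equation}
\sum_{\pi\in\Omega,\ p(\pi)\geqslant p}m(\pi,\Gamma)\ \ll\ V(\Gamma)^{2/p+\ep}
\end{equation}
as $\Gamma$ runs over {\it all} congruence subgroups of a given cocompact arithmetic lattice. For $\SL_2(\bR)$ and $\SL_2(\bC)$ this estimate serves as a substitute for the conjectures of Selberg and Ramanujan.

For these two groups, (1) has been established for congruence subgroups of particular shapes. Principal congruence subgroups were treated in [SX], and by Huntley and Katznelson [HK] in the noncocompact case. For the subgroups $\Gamma_0(q)$, $\Gamma_1(q)$ and $\Gamma(q)$ of $\SL_2(\bZ)$, see Humphries [Hu] and the work of Huxley and Iwaniec cited there. The result closest to ours is due to Fr\c{a}czyk, Harcos, Maga and Mili\'cevi\'c [FHMM]. They proved (1) for congruence subgroups of standard types, uniformly over quaternion division algebras and over number fields of bounded degree. For an arbitrary congruence subgroup of a fixed lattice, Golubev and Kamber deduce from [ABB] and [FL] the weaker exponent $1-\alpha(1-2/p)$, with some $\alpha>0$ ([GK], 2.3). For principal congruence subgroups of $\SL_n(\bZ)$, see Assing and Blomer [AB].

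\no{1.2.} We prove the conjecture for all congruence subgroups in type $A_1$. Let
$$H=\PSL_2(\bR)^a\times\PSL_2(\bC)^b,\qquad a+b\geqslant 1.$$
We show in Theorem 7.3 that {\it the estimate $(1)$ holds, with one constant, for all irreducible congruence lattices in $H$ which are defined over number fields of degree at most $d$.} The field and the quaternion algebra may vary. The lattice need not be cocompact, and it need not lie in a group of elements of norm one; in particular, maximal arithmetic lattices are included. A noncocompact lattice is defined over a field of degree $a+2b$, so for such lattices the condition on the degree is no restriction.

In \S 8 we deduce the lattice point estimate conjectured in [GK] for $\SL_2(\bR)$ and $\SL_2(\bC)$, and we determine the typical distance between two points of a compact congruence hyperbolic surface or $3$-orbifold. Our constants depend on $d$ and $\Omega$. We prove nothing uniform in the degree, and we do not pursue the uniformity in the spectral parameter obtained in [FHMM].

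\no{1.3.} We recall the description of the lattices in question; see [Bo]. Let $k$ be a number field with $b$ complex places, and $\cD$ a quaternion algebra over $k$ which splits at exactly $a$ real places. Let $G=\SL_1(\cD)$ and $G_\infty=G(k\otimes_\bQ\bR)$. Then $H$ is the quotient of $G_\infty$ by a compact normal subgroup. Up to an automorphism of $H$, an irreducible arithmetic lattice $\Gamma$ in $H$ is one that is commensurable with the image of $G(k)\cap K'$, for such a pair $(k,\cD)$ and a compact open subgroup $K'$ of $G(\bA_f)$. It is a {\it congruence lattice} if it contains this image for some $K'$. The group $\Gamma$ lies in $\cD^\times/k^\times$, and its elements are represented by elements of totally positive reduced norm. Since $H$ has only finitely many outer automorphisms, we can enlarge $\Omega$ and disregard them.

\no{1.4.} The proof runs as follows. As in [SX], it suffices to count elements of $\Gamma$ in a large ball, on average over its centre. Grouping the elements by their traces, we are led to the distribution of the trace on a compact open subgroup $K$ of $G(\bA_f)$. Earlier arguments use the explicit shape of $K$ at this point. We use only the fact that $K$ is a group: a random element of $K$ is the product $xy$ of two independent random elements, and $\Trd(xy)$ is a nondegenerate bilinear form. Vinogradov's inequality for bilinear exponential sums then bounds the Fourier coefficients of the distribution in terms of $\vol(K)$ alone (Proposition 4.2).

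The volume formula converts $\vol(K)$ into the covolume and leaves a factor $D_k^{1/2}$ to spare, where $D_k$ is the absolute value of the discriminant of $k$. On the other hand, as in [Bo] and [BP], the elements of norm one form a subgroup of $\Gamma$ whose index is essentially at most the class number of $k$. The class number is $O(D_k^{1/2+\ep})$, so the spare factor is just enough to pay for this index.

Poisson summation in the trace variable, which we use in 4.3, is familiar from [FLN] and [Al]. The treatment of the cusps in 7.2 adapts an idea of Gamburd [Ga].

\sect{2. Preliminaries}

\no{2.1.} We fix $H$ and $d$, and assume throughout that $[k:\bQ]\leqslant d$. The letter $\ep$ denotes an arbitrarily small positive number, which may change from line to line. Implied constants may depend on $d$, on $\ep$, and on the auxiliary data $C$, $Y$, $\Omega$ once these are introduced. {\it They never depend on $k$, $\cD$ or $\Gamma$.}

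Let $\fo$, $\fd$ and $h_k$ be the ring of integers, the different and the class number of $k$. We write $k_\infty=k\otimes_\bQ\bR$. For a place $v$, $|\ |_v$ is the normalized absolute value, which is the square of the usual one if $v$ is complex. If $v$ is finite, $q_v$ is the order of its residue field. A {\it box of size $Z$} is a set $\{x\in k_\infty : |x|_v\leqslant Z_v\ \text{for all}\ v|\infty\}$ with $\prod Z_v=Z$.

\no{2.2. Lemma.} {\it A box of size $Z$ contains $O(Z/N\fc)$ nonzero elements of a fractional ideal $\fc$.}
\vskip1mm

\ni{\it Proof.} A nonzero $x\in\fc$ has $\prod_{v|\infty}|x|_v\geqslant N\fc$, so there are no such elements if $Z<N\fc$. Otherwise the box is covered by $O(Z/N\fc)$ translates of a box of size $4^{-d}N\fc$. Each translate contains at most one element of $\fc$. \qed

\no{2.3.} We give $k_v$ the Haar measure with $\vol(\fo_v)=1$ if $v$ is finite, Lebesgue measure if $v$ is real, and twice Lebesgue measure if $v$ is complex. The standard $4$-form on the algebra of $2\times2$ matrices is invariant under conjugation, so it descends to a $k$-rational form $\omega_\cD$ on $\cD$. The pairing $\Trd(xy)$ has determinant $-1$ with respect to this form. Hence, for finite $v$, the measure $|\omega_\cD|_v$ is self-dual for $\psi^0_v(\Trd(xy))$, where $\psi_v^0$ is any additive character of conductor $\fo_v$.

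On the fibres of $\Nrd$, and in particular on $G$, we use the form $\omega=\omega_\cD/d\Nrd$. The Tamagawa measure $D_k^{-3/2}\prod_v|\omega|_v$ gives
$$\cX:=G(k)\backslash G(\bA)$$
total mass $1$; see [W]. If $\cO_v$ is a maximal order of $\cD_v$, then $G(k_v)\cap\cO_v$ has volume $1-q_v^{-2}$ when $\cD$ splits at $v$, and $(1-q_v^{-2})/(q_v-1)$ when it does not. In both cases the volume is less than $1$.

\no{2.4.} Let $\Gamma$ be a congruence lattice as in 1.3. Let $\widetilde\Gamma$ be its inverse image in $G(k)$, and $\Gamma_1=\widetilde\Gamma/\{\pm1\}$. Then $\Gamma_1$ is the kernel of $\Nrd:\Gamma\to k^\times/{k^\times}^2$. Let $K$ be the closure of $\widetilde\Gamma$ in $G(\bA_f)$. By strong approximation, $K$ is a compact open subgroup,
$$G(k)\cap K=\widetilde\Gamma,\qquad\text{and}\qquad \cX/K=\widetilde\Gamma\backslash G_\infty.$$
We may therefore regard functions on $\Gamma\backslash H$ as functions on $\cX$, and this preserves their mean values. Note that $\Gamma$ normalizes $K$.

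Let $\Gamma^+\supset\Gamma_1$ consist of the elements of $\Gamma$ whose reduced norm has even valuation at every finite place. If $\cD$ splits at a finite place $v$, then $\Gamma^+$ acts on the Bruhat--Tits tree of $G(k_v)$ with bounded orbits and without inversions, so it fixes a vertex. For almost all $v$, the projection of $K$ to $G(k_v)$ fixes only one vertex, the one defined by any given maximal order of $\cD$. Hence there is a maximal order $\cO$ of $\cD$ such that, for every finite $v$, the representatives of elements of $\Gamma^+$ lie in $k_v^\times\cO_v^\times$. We fix such an order and put
$$\Lambda_v=G(k_v)\cap\cO_v,\qquad \Lambda=\prod_{v<\infty}\Lambda_v\supset K,\qquad I=[\Lambda:K].$$

\no{2.5.} Let $V_1$ be the covolume of $\widetilde\Gamma$ in $G_\infty$. From 2.3 we obtain the volume formula ([Bo], [P]) in the form
\begin{equation}
V_1=\frac{D_k^{3/2}}{\vol(K)}=D_k^{3/2}\,\zeta_k(2)\,I\prod_{v\in R}(q_v-1),
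\end{equation}
where $R$ is the set of finite places at which $\cD$ ramifies. We also have
$$V_1\asymp V(\Gamma_1)=[\Gamma:\Gamma_1]\,V(\Gamma).$$

\sect{3. Upper bounds for the level and for the index $[\Gamma:\Gamma_1]$}

The level of a congruence subgroup is bounded by a power of its index; this is due to Lubotzky [L]. We need a version which is uniform in $k$ and $\cD$. For a positive integer $m$, put $\Lambda_v(m)=\Lambda_v\cap(1+m\cO_v)$.

\no{3.1. Lemma.} {\it There is a positive integer $M\ll V_1^2$ with the following property. If $S$ is the set of places of $k$ dividing $M$, then $S$ contains $R$ and the places over $2$, and
$$K=K_S\times\prod_{v\notin S}\Lambda_v,\qquad\text{where}\qquad K_S\supset\prod_{v\in S}\Lambda_v(M).$$}

\ni{\it Proof.} Let $\mathscr P_0$ consist of $2,3,5$ and the primes lying below $R$. Let $\mathscr P_1$ be the set of the remaining primes $\ell$ for which there is a place $v(\ell)$ over $\ell$ with $\Lambda_{v(\ell)}\not\subset K$. We first show that $\prod_{\ell\in\mathscr P_1}\ell\leqslant I$.

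Let $K^*=K\cap\prod_{\ell\in\mathscr P_1}\Lambda_{v(\ell)}$. Suppose that $K^*$ projects onto one of the factors $\Lambda_v\cong\SL_2(\fo_v)$. Then $K^*\cap\Lambda_v$ is a proper normal subgroup of $\Lambda_v$. The group $\Lambda_v$ is perfect, and its only nonabelian composition factor is $\PSL_2(q_v)$. By Goursat's lemma, $\PSL_2(q_v)$ is therefore a quotient of a closed subgroup of the product of the other factors. It is then a composition factor of a subgroup of $\SL_2(q')$, for a prime power $q'$ coprime to $q_v$. As the residue characteristic of $v$ is at least $7$, this contradicts Dickson's list of these subgroups ([Hp], II.8.27). So all projections of $K^*$ are proper. Since $\Lambda_{v(\ell)}$ is generated by pro-$\ell$ subgroups, its proper open subgroups have index at least $\ell$. This proves the assertion.

Now let $\mathscr P=\mathscr P_0\cup\mathscr P_1$. For $\ell\in\mathscr P$, let $U_\ell$ be the pro-$\ell$ group $\prod_{v|\ell}\Lambda_v(2\ell)$, and write $[U_\ell:K\cap U_\ell]=\ell^{a_\ell}$. A closed subgroup of $\prod U_\ell$ is the product of its intersections with the factors, so $\prod\ell^{a_\ell}\leqslant I$. An open subgroup of index $\ell^{a}$ in a pro-$\ell$ group contains all $\ell^a$-th powers. Using the logarithm and the exponential, we see that $K$ contains $\Lambda_v(2\ell^{1+a_\ell})$ for $v|\ell$. Hence $M=2\prod_{\ell\in\mathscr P}\ell^{1+a_\ell}$ has the required property, and by (2),
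$$M\ll I^2\prod_{v\in R}q_v\ll I^2\prod_{v\in R}(q_v-1)^2\leqslant V_1^2.\qed$$

\no{3.2.} We keep this $M$ and $S$. At most $d$ places lie over each prime, so $c^{\#S}\ll M^\ep$ for every fixed $c$. For $v\notin S$ the group $\Gamma$ normalizes $\Lambda_v$, and hence it fixes the corresponding vertex. Therefore
$$[\Gamma:\Gamma^+]\leqslant 2^{\#S}\ll V_1^\ep.$$
The group $\Gamma^+/\Gamma_1$ embeds in the group of square classes of $k$ with even valuation at all finite places. The latter has order at most $2^dh_k$. By Landau's bound for the class number,
\begin{equation}
[\Gamma^+:\Gamma_1]\ll D_k^{1/2+\ep}.
\end{equation}
Since $D_k^{3/2}\leqslant V_1$, it follows that $[\Gamma:\Gamma_1]\ll V_1^{1/2}$. Thus $1\leqslant V_1\ll V(\Gamma)^2$. In particular, {\it $V_1$, $D_k$ and $M$ are all bounded by a constant times a fixed power of $V(\Gamma)$.}

We also conclude that $V(\Gamma^+)\ll V(\Gamma)^{1+\ep}$. As $m(\pi,\Gamma)\leqslant m(\pi,\Gamma^+)$, it is enough to prove (1) for $\Gamma^+$. {\it From now on we assume that $\Gamma=\Gamma^+$, and we write $V=V(\Gamma)$.}

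\sect{4. The distribution of traces in a coset of $K$}

\no{4.1.} We fix $\gamma_0\in\cD^\times$ representing an element of $\Gamma$, and put $n=\Nrd(\gamma_0)$. By 2.4 we can write $\gamma_0=zg$, where $z$ is an id\`ele, $g_v\in\cO_v^\times$ for finite $v$, and $g_v\in G(k_v)$ for $v|\infty$. Then $|z_v|_v^2=|n|_v$ for all $v$, so $z$ has norm $1$. Let $\fa$ be the fractional ideal defined by $z$; thus $N\fa=\prod_{v|\infty}|z_v|_v$.

Let $\kappa$ be a Haar-random element of $K$. Then $\Trd(\gamma_0\kappa)\in\fa\widehat\fo$. Let $\psi=\psi_\infty\psi_f$ be the standard character of $\bA/k$. For $\xi\in k$, put
$$c(\xi)={\mathbb E}\ \psi_f\big(\xi\,\Trd(\gamma_0\kappa)\big).$$

\no{4.2. Proposition.} {\it Let $\xi\in k^\times$, and let $\ff$ be the denominator of the ideal $\xi\fa\fd$. Then
$$|c(\xi)|\leqslant\frac{1}{N\ff\cdot\vol(K)}=\frac{V_1}{D_k^{3/2}\,N\ff}.$$}

\ni{\it Proof.} Since $\vol(K)\leqslant1$, we may assume that $\ff\ne\fo$. Let $\Sigma$ be the set of places dividing $\ff$, and $K_\Sigma$ the projection of $K$ to $G(k_\Sigma)$. By 2.3, $\vol(K_\Sigma)\geqslant\vol(K)$. The places outside $\Sigma$ contribute nothing to the character. So, for some $\eta\in k_\Sigma^\times$ which generates $\ff^{-1}\fo_\Sigma$, the number $c(\xi)$ is the mean of
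$$\psi^0_\Sigma\big(\Trd(\eta g\,xy)\big)$$
over $(x,y)\in K_\Sigma\times K_\Sigma$.

This expression depends only on $x$ and $y$ modulo $\ff\cO_\Sigma$. We may thus take the mean over $U\times U$ instead, where $U=K_\Sigma(1+\ff\cO_\Sigma)$. This is an open subgroup of $\cO_\Sigma^\times$, and $|\omega_\cD|$ is a Haar measure on it. Hence
$$c(\xi)=\vol(U)^{-2}\int_U\widehat{1_U}(\eta gx)\,dx.$$
Multiplication by $\eta g$ multiplies volumes in $\cD_\Sigma$ by $N\ff^{\,4}$. The Cauchy--Schwarz inequality and the Plancherel formula give
$$|c(\xi)|\leqslant N\ff^{-2}\,\vol(U)^{-1}.$$
Each $\cO_v$ contains the ring of integers of the unramified quadratic extension of $k_v$. Therefore $\Nrd(U)\supset1+\ff\fo_\Sigma$. Integrating over the fibres of $\Nrd$, we get
$$\vol(U)=\vol(\Nrd\,U)\cdot\vol\big(U\cap G(k_\Sigma)\big)\geqslant N\ff^{-1}\vol(K_\Sigma).$$
This proves the inequality, and the equality is (2). \qed

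\no{4.3.} For a nonzero integral ideal $\fm$ and $t\in\fa$, let
$$w_\fm(t)=N\fm\cdot{\rm Prob}\big(\Trd(\gamma_0\kappa)\equiv t\ \bmod\ \fm\fa\big).$$
Let $B$ be a box of size $X\cdot N\fa$. By dilating a fixed function at each infinite place, we obtain a Schwartz function $\phi\geqslant0$ on $k_\infty$ with the following properties: $\phi\geqslant 1$ on $B$; $|\widehat\phi|\ll X\cdot N\fa$; and $\widehat\phi$ is supported in a box of size $O(1/(X\cdot N\fa))$. The Fourier coefficients of the function $w_\fm$ on $\fa/\fm\fa$ are the numbers $c(\xi)$. So the Poisson formula gives
$$\sum_{t\in\fa}\phi(t)w_\fm(t)\leqslant\frac1{D_k^{1/2}N\fa}\sum_{\xi\in(\fm\fa\fd)^{-1}}|\widehat\phi(\xi)|\,|c(\xi)|.$$
The term $\xi=0$ contributes $O(XD_k^{-1/2})$. For each divisor $\ff$ of $\fm$, Lemma 2.2 shows that the support of $\widehat\phi$ contains $O(D_kN\ff/X)$ nonzero elements of $(\ff\fa\fd)^{-1}$. By Proposition 4.2, those $\xi$ for which $\xi\fa\fd$ has denominator exactly $\ff$ contribute $O(V_1/D_k)$. Writing $\tau(\fm)$ for the number of divisors of $\fm$, we have proved the following.

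\no{4.4. Corollary.} {\it If $B$ is a box of size $X\cdot N\fa$, then
$$D_k^{1/2}\sum_{t\in\fa\cap B}w_\fm(t)\ll X+\tau(\fm)\,V_1D_k^{-1/2}.$$}

\sect{5. The elliptic elements}

\no{5.1.} For $F=\bR$ or $\bC$ we give $F^2$ the norm $\|e\|=|\rho|_F$, where $\rho$ is the Euclidean length of $e$. For $g\in\PGL_2(F)$, let $\|g\|$ be the operator norm of a representative, divided by the square root of the normalized absolute value of its determinant.

We fix an infinite place $v_o$ at which $\cD$ splits, and a constant $C\geqslant2$. For $X\geqslant4$, define a function $\Phi_X$ on $H$ as follows. We set $\Phi_X(g)=\|g_{v_o}\|^{-1}$ if $\|g_{v_o}\|\leqslant X$ and $\|g_v\|\leqslant C$ at the other split infinite places, and $\Phi_X(g)=0$ otherwise. We want to bound the mean value of
$$\mathscr N_X(x)=\sum_{\gamma\in\Gamma}\Phi_X(x^{-1}\gamma x).$$
We call $\gamma$ {\it elliptic} if $\Trd(\gamma)^2-4\,\Nrd(\gamma)$ is not a square in $k$. If $\cD$ is a division algebra, then every $\gamma\neq1$ in $\Gamma$ is elliptic.

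\no{5.2.} For $u,s\in k_v$ with $u\ne0$ and $s^2\neq4u$, and a function $F$ on $\cD_v$, put
$$\mu_v(F;u,s)=\int_{\Nrd\,y=u,\ \Trd\,y=s}F(y)\ \Big|\frac{\omega_\cD}{d\Nrd\wedge d\Trd}\Big|_v.$$
The form occurring here is homogeneous of degree $1$ under scalar multiplication. If $\cD$ splits at $v$, write $y=\left(\begin{smallmatrix}\alpha&\beta\\ \beta'&s-\alpha\end{smallmatrix}\right)$. The surface is then given by $\beta\beta'=-Q(\alpha)$, where $Q(\alpha)=\alpha^2-s\alpha+u$, and the measure is $d\alpha\,d\beta/|\beta|_v$. We need two consequences.

\vskip1mm
\ni(i) {\it Let $v$ be infinite.} If $\cD$ splits at $v$, the part of the surface where $|\alpha|_v,|\beta|_v,|\beta'|_v\leqslant Z$ has measure
$$\ll\int_{|\alpha|_v\leqslant Z}\log^+\frac{Z^2}{|Q(\alpha)|_v}\,d\alpha\ll Z.$$
This is uniform in $s$ and $u$, as one sees by factoring $Q$ over $\bC$. If $\cD$ does not split at $v$, the whole surface for $u=1$ has bounded measure. A dyadic decomposition at $v_o$ now shows that
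$$\mu_\infty(\Phi_X;1,s)\ll\log X,$$
and this integral vanishes unless $|s|_{v_o}\ll X$ and $|s|_v\ll1$ at the other infinite places.

\vskip1mm
\ni(ii) {\it Let $v\notin S$ be finite, and $u\in\fo_v^\times$.} Then $\mu_v(1_{\cO_v};u,s)$ vanishes unless $s\in\fo_v$, and in that case
$$\mu_v(1_{\cO_v};u,s)=(1-q_v^{-1})\int_{\fo_v}\big(1+v(Q(\alpha))\big)\,d\alpha\leqslant1+q_v^{-1}.$$
Indeed, if $r$ is a root of $Q$ and $j\geqslant0$ is an integer, the set of $\alpha$ with $v(\alpha-r)>j$ has measure at most $q_v^{-j-1}$. If $s^2-4u$ is a unit, the integral equals $1+q_v^{-1}$ or $1-q_v^{-1}$, according as $Q$ does or does not split.

\no{5.3.} We return to the notation of 4.1 and put $u=n/z^2=\Nrd(g)$. For $s\in\fo_S$ such that $\delta:=s^2-4u$ has no zero component, let
$$w(s)=\vol(K_S)^{-1}\mu_S(1_{g_SK_S};u,s).$$
By Fubini's theorem, $w$ is the density on $\fo_S$ of the random variable $\Trd(g_S\kappa_S)$. We claim that
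\begin{equation}
w(s)\leqslant w(s')\qquad\text{whenever}\qquad s'\equiv s\pmod{8M\delta}.
\end{equation}
In fact $(s'^2-4u)/\delta\equiv1\pmod{8M}$, so by Hensel's lemma this quotient equals $\lambda^2$ with $\lambda\equiv1\pmod{4M}$. The map
$$y\longmapsto y'=s'/2+\lambda\,(y-s/2)$$
carries the surface for $(u,s)$ onto the surface for $(u,s')$. It multiplies the form by the unit $\lambda$, so it preserves measure. If $y\in g_SK_S$, then $y'-y\in M\cO_S$, and hence $y^{-1}y'\in K_S$ by Lemma 3.1. This proves (4).

\no{5.4.} Let $F$ be the function on $\{y\in\cD\otimes_k\bA:\Nrd(y)=n\}$ which is the product of $\Phi_X$ and the characteristic function of $\gamma_0K$. It is invariant under conjugation by $K$, because $\gamma_0$ normalizes $K$. By 2.4, the elliptic elements of the coset $\gamma_0\Gamma_1$ contribute at most $\sum_tJ(t)$ to the mean of $\mathscr N_X$, where
$$J(t)=\int_\cX\ \sum_{y\in W_t(k)}F(x^{-1}yx)\,dx.$$
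Here $W_t$ is the surface $\Nrd=n$, $\Trd=t$, and $t$ runs over the elements of $k$ for which $E=k(\sqrt{t^2-4n})$ is a quadratic extension.

Let $\chi$ be the quadratic character of $E/k$, and assume that $W_t(k)$ is nonempty. The surface $W_t$ is a homogeneous space of $G$ whose stabilizers are isomorphic to the norm one torus $T$ of $E/k$. By Hasse's norm theorem, $H^1(k,T)$ injects into $\prod_vH^1(k_v,T)$. Hence distinct $G(k)$-orbits in $W_t(k)$ lie in distinct $G(\bA)$-orbits in $W_t(\bA)$. The Tamagawa measure of $T$ is defined with the convergence factors $L_v(1,\chi)$ at the finite places and the global factor $L(1,\chi)^{-1}$, and the Tamagawa number of $T$ is $2$; see [O]. Unfolding each orbit, we obtain
$$J(t)\leqslant2\,L(1,\chi)\,D_k^{-1}\int_{W_t(\bA)}F\ \prod_{v|\infty}d\mu_v\prod_{v<\infty}L_v(1,\chi)^{-1}d\mu_v.$$

We now divide the variable of integration by the id\`ele $z$. This does not change the measure, since $z$ has norm $1$. The local factors become those of 5.2 and 5.3, with $s=t/z$. In particular, $J(t)=0$ unless $t\in\fa\cap B$, where $B$ is a box of size $O(X\cdot N\fa)$ independent of $t$. For such $t$, the ideal $\fe=(t^2-4n)\fa^{-2}$ is integral and has norm $O(X^2)$.

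The conductor of $\chi$ divides $\fe$, so the convexity bound gives $L(1,\chi)\ll(XD_k)^\ep$. By 5.2(ii), a finite place outside $S$ contributes the factor $1-q_v^{-2}$ if it does not divide $\fe$, and at most $(1+q_v^{-1})^2$ if it does. Also $\vol(K_S)\asymp\vol(K)=D_k^{3/2}/V_1$. Altogether,
$$J(t)\ll(XV)^\ep\,V_1^{-1}D_k^{1/2}\,w(t/z).$$

Let $\fm$ be the part of $8M\fe$ supported on $S$. Averaging (4) over $s'$ gives $w(t/z)\leqslant w_\fm(t)$. The ideal $\fm$ depends on $t$, but it is supported on $S$ and has norm at most some $Z\ll M^dX^2$. The sum of $\tau(\fm)$ over all such ideals is at most
$$Z^\ep\prod_{v\in S}(1-q_v^{-\ep})^{-2}\ll(ZM)^\ep.$$
Summing Corollary 4.4 over these ideals, we find that
$$\sum_tJ(t)\ll(XV)^\ep\big(X/V_1+D_k^{-1/2}\big).$$
Finally we sum over the cosets of $\Gamma_1$ in $\Gamma$. Their number is $O(V_1/V)$, and by (3) it is also $O(D_k^{1/2+\ep})$. We obtain the following.

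\no{5.5. Proposition.} {\it The elliptic elements of $\Gamma$ contribute $O\big((XV)^\ep(1+X/V)\big)$ to the mean value of $\mathscr N_X$.}

\sect{6. The elements which fix a cusp}

\no{6.1.} In 6.1 and 6.2 we assume that $\cD=M_2(k)$. After conjugating $\Gamma$ by an element of $G(k)$, we may assume that $\cO$ is the ring of endomorphisms of a lattice ${\mathfrak b}_1e_1\oplus{\mathfrak b}_2e_2$. This lattice defines a norm on $k_v^2$ for each finite $v$. At the infinite places we use the norms of 5.1, and we multiply one of them by a constant so that $\prod_v\|e_1\|_v\|e_2\|_v=1$. For a line $l=ke$ in $k^2$ and $x\in G(\bA)$, define
$$\Ht_l(x)=\prod_v\|x_v^{-1}e\|_v^{-2}.$$
Let $l\ne l'$, and let $\Pi_v$ be the projection onto $x_v^{-1}l$ along $x_v^{-1}l'$. The projection onto a vector $e$ along $e'$ has operator norm $\|e\|\|e'\|/\|e\wedge e'\|\geqslant1$. So the product formula gives
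\begin{equation}
\Ht_l(x)\,\Ht_{l'}(x)=\prod_v\|\Pi_v\|_{\rm op}^{-2}\leqslant1.
\end{equation}

Let $P$ be the stabilizer in $G$ of the line $ke_1$, and write $\Ht$ for the height of this line. By (5), the part of $P(k)\backslash G(\bA)$ where $\Ht>1$ maps injectively to $\cX$. By the Iwasawa decomposition, the image under $\Ht$ of the measure on $P(k)\backslash G(\bA)$ is $c_k\,dr/r^2$ for a constant $c_k$. The injectivity shows that $c_k\leqslant1$.

For a fixed $Y\geqslant1$, let $\cX_Y$ be the set of $x\in\cX$ such that $\Ht_l(x)\leqslant Y$ for every line $l$.

\no{6.2. Proposition.} {\it The nonelliptic elements $\gamma\neq1$ of $\Gamma$ contribute $O\big((\log X)^3\big)$ to the integral of $\mathscr N_X$ over $\cX_Y$.}
\vskip1mm

\ni{\it Proof.} Let $F^*$ be the function on $\PGL_2(\bA)$ which is the product of $\Phi_X$, defined by the same formula as before, and the characteristic function of the image of $\prod\cO_v^\times$. We may replace the sum over $\Gamma$ by the sum of $F^*(x^{-1}\gamma x)$ over all nonelliptic $\gamma\ne1$ in $\PGL_2(k)$.

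Represent $\gamma$ by a matrix with eigenvalues $\lambda$ and $1$, put $y=x^{-1}\gamma x$, and suppose that $F^*(y)\neq0$. Then $\lambda$ is a unit, and $|\lambda|_v\asymp1$ at the infinite places other than $v_o$. The product formula gives the same at $v_o$. By Lemma 2.2 there are $O(1)$ possibilities for $\lambda$. Moreover
$$\prod_v\|y_v-1\|_{\rm op}\ll X.$$
If $\lambda=1$, this product equals $\Ht_l(x)^{-1}$, where $l$ is the line fixed by $\gamma$. If $\lambda\neq1$, then $(y-1)/(\lambda-1)$ is a projection, and (5) applies to the two eigenlines. In both cases $\gamma$ has an eigenline $l$ with $\Ht_l(x)\gg1/X$. Unfolding the sum over $l$, we bound the required quantity by the integral of
\begin{equation}
\sum_{(\lambda,\beta)\ne(1,0)}F^*\Big(x^{-1}\begin{pmatrix}\lambda&\beta\\0&1\end{pmatrix}x\Big)
\end{equation}
over the part of $P(k)\backslash G(\bA)$ where $1/X\ll\Ht(x)\leqslant Y$.

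The function (6) is right invariant under the group which preserves all the norms. So we may take
$$x=\begin{pmatrix}1&\nu\\0&1\end{pmatrix}\begin{pmatrix}\alpha&0\\0&\alpha^{-1}\end{pmatrix},\qquad \nu\in k\backslash\bA,\quad\alpha\in\bA^\times.$$
The upper right entry of $y$ is then $\alpha^{-2}(\beta+(\lambda-1)\nu)$. Consider the terms with $\|y_{v_o}\|\asymp Z$, where $Z\ll X$ is a power of $2$. Each is $O(1/Z)$. For these terms, $\beta+(\lambda-1)\nu$ lies in the product of $\fc\widehat\fo$ and a box of size $O(Z\,\Ht(x)N\fc)$, where the fractional ideal $\fc$ and the box do not depend on $\nu$. If $\lambda=1$, Lemma 2.2 shows that there are $O(Z\,\Ht(x))$ such $\beta\ne0$. If $\lambda\ne1$, the mean over $\nu$ of the number of such $\beta$ is the measure of this ad\`elic set, for the Haar measure with $\vol(k\backslash\bA)=1$. This is again $O(Z\,\Ht(x))$.

Hence the mean of (6) over $\nu$ is $O(\Ht(x)\log X)$. Integration against $c_k\,dr/r^2$ gives $O(\log X\cdot\log XY)$, which suffices. \qed

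\vskip2mm
If $\cD$ is a division algebra we put $\cX_Y=\cX$. The identity element contributes $1$ to $\mathscr N_X$. So Propositions 5.5 and 6.2 yield the following, for every $\cD$.

\no{6.3. Theorem.} {\it For $\Gamma=\Gamma^+$ and $X\geqslant4$,
$$\int_{\cX_Y}\mathscr N_X(x)\,dx\ll(XV)^\ep\,(1+X/V).$$}

\sect{7. The multiplicities of nontempered representations}

\no{7.1.} Let $F=k_{v_o}$. The nontempered irreducible unitary representations of $\SL_2(F)$ are the spherical representations $\pi_\theta$ with $0<\theta\leqslant1/2$; see [Kn], Chapter XVI. Here $\pi_{1/2}$ is trivial, and $2/p(\pi_\theta)=1-2\theta$. For $0\leqslant\theta\leqslant1/2$, the spherical function $\varphi_\theta(g)$ is the mean of $\|ge\|^{2\theta-1}$ over the unit vectors $e\in F^2$. Since $\varphi_0(g)\ll\|g\|^{-1}\log(2\|g\|)$, we have
$$\|g\|^{2\theta-1}\leqslant\varphi_\theta(g)\ll\|g\|^{2\theta-1}\log(2\|g\|).$$

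For $T\geqslant2$, the set $\{\|g\|\leqslant T\}$ in $\PSL_2(F)$ has volume $\asymp T^2$. Let $h_T$ be $1/T$ times its characteristic function. It acts on the spherical vector of $\pi_\theta$ by the scalar $\widehat h_T(\theta)=\int h_T\varphi_\theta$, and
\begin{equation}
T^{2\theta}\ll\widehat h_T(\theta)\ll T^{2\theta}\log T.
\end{equation}
The function $f_T(g)=\int h_T(gy)h_T(y)\,dy$ vanishes for $\|g\|>T^2$. It is a spherical matrix coefficient of the regular representation, so by [CHH],
\begin{equation}
f_T(g)\leqslant\|h_T\|_2^2\,\varphi_0(g)\ll\|g\|^{-1}\log T.
\end{equation}
We write $R(h)$ for the operator given by $R(h)\phi(x)=\int h(g)\phi(xg)\,dg$.

\no{7.2. Lemma.} {\it For each $\theta_0>0$ there is a number $Y$, depending only on $\theta_0$, with the following property. Suppose that $\phi\in L^2(\cX)$ is spherical at $v_o$ and generates $\pi_\theta$ there, with $\theta\geqslant\theta_0$. Then
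$$\int_{\cX_Y}|\phi|^2\geqslant\frac34\int_\cX|\phi|^2.$$}

\ni{\it Proof.} We may assume that $\cD=M_2(k)$. By (7), we can choose $T$ so that $\widehat h_T(\theta)\geqslant2\,\widehat h_T(0)$ for all $\theta\geqslant\theta_0$. We take $Y=T^2$.

On $P(k)\backslash G(\bA)$, the operator $R(h_T)$ is symmetric and preserves positivity. It has the positive eigenfunction $\Ht^{1/2}$, with eigenvalue $\widehat h_T(0)$. By Schur's test, its norm on $L^2$ is at most $\widehat h_T(0)$. Let $\phi_1$ be the function on $P(k)\backslash G(\bA)$ which equals $\phi$ where $\Ht>1$ and vanishes elsewhere. By 6.1, $\|\phi_1\|_2\leqslant\|\phi\|_2$.

Right translation by an element of the support of $h_T$ changes $\Ht$ by a factor at most $T^2$. Therefore $R(h_T)\phi_1=\widehat h_T(\theta)\phi$ on the set where $\Ht>Y$. This set maps bijectively onto the complement of $\cX_Y$. So the $L^2$-norm of $\phi$ on that complement is at most $\frac12\|\phi\|_2$. \qed

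\no{7.3. Theorem.} {\it Let $H=\PSL_2(\bR)^a\times\PSL_2(\bC)^b$. Let $\Omega$ be a compact subset of its unitary dual, $d$ a positive integer, $p>2$ and $\ep>0$. Then for every irreducible congruence lattice $\Gamma$ in $H$ which is defined over a number field of degree at most $d$,
$$\sum_{\pi\in\Omega,\ p(\pi)\geqslant p}m(\pi,\Gamma)\ \ll\ V(\Gamma)^{2/p+\ep}.$$
The implied constant depends only on $H$, $d$, $\Omega$, $\ep$ and $p$. For cocompact $\Gamma$ it is independent of $p$. If $a+b=1$, the condition $\pi\in\Omega$ can be omitted.}
\vskip1mm

\ni{\it Proof.} By 3.2 we may assume that $\Gamma=\Gamma^+$. Put $\theta_0=1/2-1/p$. If $p(\pi)\geqslant p$, then one of the factors of $\pi$ is $\pi_\theta$ with $\theta\geqslant\theta_0$. It is enough to count the representations for which this happens at a given place $v_o$. Write $H=\PSL_2(k_{v_o})\times H'$ and $\pi=\pi_\theta\otimes\pi'$.

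For a nonnegative $h'\in C_c(H')$, the condition $\|\pi'(h')\|>1/2$ is open in $\pi$. Every $\pi$ satisfies it for a suitable approximate identity $h'$. Since $\Omega$ is compact, we may assume that it holds for one fixed $h'$. If $H'$ is trivial, this step is not needed.

Let $X=T^2=\max(V,4)$ and $h=h_T\otimes h'$. By (8), for a suitable $C$ depending on $h'$,
$$f(g):=\int_Hh(gy)h(y)\,dy\ll\Phi_X(g)\log X.$$
Take $N$ mutually orthogonal irreducible subspaces of $L^2(\Gamma\backslash H)$ of the kind being counted. In the $j$-th one choose a unit vector $\phi_j$ which is the tensor product of the spherical vector and a unit vector $e'$ with $\|\pi'(h')e'\|\geqslant1/2$. Apply Bessel's inequality to the function $y\mapsto\sum_\gamma h(x^{-1}\gamma y)$ on $\Gamma\backslash H$. This gives
\begin{equation}
\sum_j|R(h)\phi_j(x)|^2\leqslant\sum_{\gamma\in\Gamma}f(x^{-1}\gamma x)\ll\mathscr N_X(x)\log X.
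\end{equation}

By (7), the mean of $|R(h)\phi_j|^2$ over $\cX$ is $\gg X^{2\theta_0}/V$. Choose $Y$ as in Lemma 7.2; this is the only place where a constant depends on $p$, and it is not needed if $\Gamma$ is cocompact. Integrating (9) over $\cX_Y$ and using Theorem 6.3, we obtain
$$N\,X^{2\theta_0}/V\ll V^\ep.$$
Since $X\asymp V$ and $1-2\theta_0=2/p$, the theorem follows. \qed

\no{7.4. Remark.} In [GK] the fixed cocompact arithmetic lattice $\Gamma_0$ is not required to be a congruence lattice itself. A congruence subgroup $\Gamma'$ of $\Gamma_0$ then has bounded index in a congruence lattice $\Gamma$. The proof above applies to $\Gamma'\cap\Gamma^+$, because the middle term of (9) only decreases on passing to a subgroup. Thus Conjecture 1.1 of [GK] holds, as stated there, for $\SL_2(\bR)$ and $\SL_2(\bC)$.

\sect{8. Some geometric consequences}

In this section $a+b=1$, so $H$ acts on hyperbolic space of dimension $r=2$ or $3$.

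\no{8.1. Proposition.} {\it Fix $k$, $\cD$ and a maximal order $\cO$, and let $\Gamma_0=G(k)\cap\cO$. For every congruence subgroup $\Gamma$ of $\Gamma_0$, of index $I$, and every $X\geqslant1$,
$$\frac1I\sum_{y\in\Gamma\backslash\Gamma_0}\#\{\gamma\in\Gamma:\|y^{-1}\gamma y\|\leqslant X\}\ll_{\Gamma_0,\ep}(XI)^\ep\,\big(X+X^2/I\big).$$}

\ni{\it Proof.} We may assume that $-1\in\Gamma$. The image of $\Gamma$ in $H$ equals its subgroup $\Gamma^+$, its covolume is $\asymp I$, and we can use the given order $\cO$ in 2.4. Fix a compact neighbourhood $U$ of $1$ in $G_\infty$, and choose $Y$ so that $\Gamma_0U$ maps into $\cX_Y$. For $x\in yU$, the number being averaged is $O(X\mathscr N_{X'}(x))$, where $X'\geqslant 4$ is a fixed multiple of $X$. The sets $\Gamma yU$ cover each point of $\Gamma\backslash G_\infty$ boundedly often. Now apply Theorem 6.3. \qed

\no{8.2.} For $X\leqslant I$, Proposition 8.1 is the weak injective radius property of [GK]. It is unaffected by passing to subgroups of bounded index. Hence Conjecture 2.4 of [GK] holds for $\SL_2(\bR)$ and $\SL_2(\bC)$, for cocompact and noncocompact lattices alike. By [GJ] and [JL], congruence lattices have a uniform spectral gap: a nontrivial $\pi_\theta$ can occur only if $\theta\leqslant1/4$. Theorem 1.5 of [GK] says that these two properties together imply Sarnak's optimal lifting property. So that property holds for every sequence of congruence subgroups of $\Gamma_0$ whose indices tend to infinity.

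\no{8.3. Proposition.} {\it For every $\eta>0$ there is an $\eta'>0$ with the following property. Let $\Gamma$ be a cocompact congruence lattice in $H$, defined over a field of degree at most $d$. In the hyperbolic orbifold defined by $\Gamma$, the proportion of pairs of points at distance greater than
$$(1+\eta)\,\frac{\log V(\Gamma)}{r-1}$$
is $O_{d,\eta}\big(V(\Gamma)^{-\eta'}\big)$.}
\vskip1mm

\ni{\it Proof.} A covering map does not increase distances. So by 3.2, after decreasing $\eta$, we may assume that $\Gamma=\Gamma^+$. We may also assume that $V$ is large. Let $T^2=V^{1+\eta/2}$, and let $\mathscr K(x,y)$ be the kernel of $R(h_T)R(h_2)$ on the orbifold. It vanishes unless
$$(r-1)\,{\rm dist}(x,y)\leqslant2\log(2T).$$
By (7), the square of its eigenvalue on the constants is $\asymp T^2$.

We bound the sum of the squares of its other eigenvalues. By (8) and Theorem 6.3, the square of the Hilbert--Schmidt norm of $R(h_2)$ is $O(V^{1+\ep})$. On tempered representations $R(h_T)$ has norm at most $\widehat h_T(0)\ll\log T$. So these contribute $O(V^{1+\ep})$. For the others, integrating (9) gives $\sum_jV^{2\theta_j}\ll V^{1+\ep}$. As $\theta_j\leqslant1/4$, (7) shows that they contribute $O(V^{1+\eta/4+\ep})$.

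Chebyshev's inequality now shows that $\mathscr K$ vanishes on a proportion $O(V^{-\eta/4+\ep})$ of the pairs. \qed

\vskip2mm
The constant $1/(r-1)$ cannot be lowered, since a hyperbolic ball of radius $\rho$ has volume $O(e^{(r-1)\rho})$.

\sect{References}

\ni[ABB] Ab\'ert, M., Bergeron, N., Biringer, I., Gelander, T., Nikolov, N., Raimbault, J., Samet, I., {\it On the growth of $L^2$-invariants for sequences of lattices in Lie groups.} Ann.\ of Math.\ {\bf 185} (2017), 711--790.
\vskip1mm

\ni[Al] Altu\u g, S.\,A., {\it Beyond endoscopy via the trace formula: 1. Poisson summation and isolation of special representations.} Compos.\ Math.\ {\bf 151} (2015), 1791--1820.
\vskip1mm

\ni[AB] Assing, E., Blomer, V., {\it The density conjecture for principal congruence subgroups.} Duke Math.\ J.\ {\bf 173} (2024); arXiv:2204.08868.
\vskip1mm

\ni[Bo] Borel, A., {\it Commensurability classes and volumes of hyperbolic $3$-manifolds.} Ann.\ Scuola Norm.\ Sup.\ Pisa (4) {\bf 8} (1981), 1--33.
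\vskip1mm

\ni[BP] Borel, A., Prasad, G., {\it Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups.} Publ.\ Math.\ IHES {\bf 69} (1989), 119--171.
\vskip1mm

\ni[CHH] Cowling, M., Haagerup, U., Howe, R., {\it Almost $L^2$ matrix coefficients.} J.\ Reine Angew.\ Math.\ {\bf 387} (1988), 97--110.
\vskip1mm

\ni[FL] Finis, T., Lapid, E., {\it An approximation principle for congruence subgroups.} J.\ Eur.\ Math.\ Soc.\ {\bf 20} (2018), 1075--1138.
\vskip1mm

\ni[FHMM] Fr\c{a}czyk, M., Harcos, G., Maga, P., Mili\'cevi\'c, D., {\it The density hypothesis for horizontal families of lattices.} Amer.\ J.\ Math.\ {\bf 146} (2024); arXiv:2007.13961.
\vskip1mm

\ni[FLN] Frenkel, E., Langlands, R., Ng\^o, B.\,C., {\it Formule des traces et fonctorialit\'e: le d\'ebut d'un programme.} Ann.\ Sci.\ Math.\ Qu\'ebec {\bf 34} (2010), 199--243.
\vskip1mm

\ni[Ga] Gamburd, A., {\it On the spectral gap for infinite index ``congruence'' subgroups of $\SL_2(\bZ)$.} Israel J.\ Math.\ {\bf 127} (2002), 157--200.
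\vskip1mm

\ni[GJ] Gelbart, S., Jacquet, H., {\it A relation between automorphic representations of ${\rm GL}(2)$ and ${\rm GL}(3)$.} Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ (4) {\bf 11} (1978), 471--542.
\vskip1mm

\ni[GK] Golubev, K., Kamber, A., {\it On Sarnak's density conjecture and its applications.} Forum Math.\ Sigma {\bf 11} (2023). We follow the numbering of arXiv:2004.00373.
\vskip1mm

\ni[Hu] Humphries, P., {\it Density theorems for exceptional eigenvalues for congruence subgroups.} Algebra Number Theory {\bf 12} (2018), 1581--1610.
\vskip1mm

\ni[HK] Huntley, J., Katznelson, Y., {\it Density theorems for congruence groups in real rank $1$.} Duke Math.\ J.\ {\bf 71} (1993), 463--473.
\vskip1mm

\ni[Hp] Huppert, B., {\it Endliche Gruppen I.} Springer, Berlin (1967).
\vskip1mm

\ni[JL] Jacquet, H., Langlands, R., {\it Automorphic forms on ${\rm GL}(2)$.} Lecture Notes in Math.\ {\bf 114}, Springer, Berlin (1970).
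\vskip1mm

\ni[Kn] Knapp, A.\,W., {\it Representation theory of semisimple groups.} Princeton Univ.\ Press, Princeton (1986).
\vskip1mm

\ni[L] Lubotzky, A., {\it Subgroup growth and congruence subgroups.} Invent.\ Math.\ {\bf 119} (1995), 267--295.
\vskip1mm

\ni[O] Ono, T., {\it On the Tamagawa number of algebraic tori.} Ann.\ of Math.\ {\bf 78} (1963), 47--73.
\vskip1mm

\ni[P] Prasad, G., {\it Volumes of $S$-arithmetic quotients of semi-simple groups.} Publ.\ Math.\ IHES {\bf 69} (1989), 91--117.
\vskip1mm

\ni[SX] Sarnak, P., Xue, X., {\it Bounds for multiplicities of automorphic representations.} Duke Math.\ J.\ {\bf 64} (1991), 207--227.
\vskip1mm

\ni[W] Weil, A., {\it Adeles and algebraic groups.} Progress in Math.\ {\bf 23}, Birkh\"auser, Boston (1982).

\end{document}
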